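\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\oW{\overline W}
\def\oD{\overline D}
\def\oa{\overline a}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\cI{{\cal I}}
\def\cL{{\cal L}}
\def\mint{\mathop{-\mkern-17mu\int}\nolimits}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Optimal exponents in the periodic homogenization of convex energies with a Dirichlet condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the homogenization error for the minimum of an arbitrary periodic convex energy with $p$-growth, $p\ge1$. Neither smoothness nor strict convexity is assumed. For scalar problems whose data satisfy the bounded slope condition, the error is $O(\eps^{1-\gamma})$ for every $\gamma>0$, in every dimension. For systems with Lipschitz data it is $O(\eps^{1/2})$. The exponents $1$ and $1/2$ cannot be increased.
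\end{abstract}

\section{Introduction}

We study the minimization problem
\begin{equation}\label{pb}
m_\eps=\inf\Big\{\int_\Omega W\Big({x\over\eps},\nabla u\Big)dx\;\Big|\; u\in g+W^{1,p}_0(\Omega;\R^N)\Big\},
\end{equation}
where $\Omega\subset\R^n$ ($n\ge2$) is a bounded Lipschitz domain and $g$ is Lipschitz continuous. The integrand $W(y,\xi)\ge0$ is measurable and $\Z^n$-periodic in $y$, convex in $\xi$, and
\begin{equation}\label{growth}
\Lambda^{-1}|\xi|^p-\Lambda\le W(y,\xi)\le\Lambda(1+|\xi|^p),\qquad 1\le p<\infty .
\end{equation}
By the classical theory (see \cite{Mar}, \cite{BD}, and \cite{CDA} for the unfolding approach), $m_\eps$ tends to the infimum $m_0$ of $E_0(u)=\int_\Omega\oW(\nabla u)$ over the same set, where
\begin{equation}\label{cell}
\oW(\xi)=\inf_{\chi\in W^{1,p}_{per}(Y;\R^N)}\int_YW(y,\xi+\nabla\chi)\,dy,\qquad Y=]0,1[^n .
\end{equation}
Our purpose is to find the speed of this convergence with no further assumption on $W$.

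For linear problems, error estimates with measurable coefficients were obtained by unfolding in \cite{G1} and by shifts in \cite{ZP}. In \cite{G2}, Griso treats a non-homogeneous Dirichlet condition for which the homogenized solution is not $H^2$ up to the boundary. Nonlinear estimates are known for Lipschitz and strongly monotone operators (see \cite{Pa}, \cite{WXZ1}, and \cite{AS} for random media). For equations of $p$-Laplace type we refer to \cite{WXZ2} and \cite{KS}; there, the structure inherited by the homogenized operator is already a difficulty. These works draw on some regularity of the homogenized solution, or of the correctors with respect to the slope $\xi$. Under \eqref{growth} alone both are missing: $\oW$ may have corners and flat parts, and correctors need not be unique. Corners already occur for the area functional of a smooth periodic metric \cite{CGN}. We know of no earlier determination of the exponent in this generality. For integrals along curves the rate is $\eps$. This is the theorem of Burago \cite{Bu}, which Tran and Yu \cite{TY} extended to convex Hamilton--Jacobi equations; it is proved by cutting and reassembling curves.

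Our main result (Theorem \ref{main}) is a counterpart of this theorem for multiple integrals. If $N=1$, $\Omega$ is convex and $g$ satisfies the bounded slope condition, then
\begin{equation}\label{res1}
|m_\eps-m_0|\le C_\gamma\,\eps^{1-\gamma}\qquad\hbox{for every }\gamma>0 .
\end{equation}
It applies for instance to $b(y)|\xi|^p$, to the least gradient integrand $b(y)|\xi|$, to polyhedral integrands and to Bingham-type energies. When $W$ is uniformly convex of order $p\ge2$, we deduce a global $L^p$ estimate of order $\eps^{1/p-\gamma}$ for the unfolded gradient (Corollary \ref{corr}). The exponents $1$ and $1/p$ are optimal. For systems, in any Lipschitz domain, we prove
\begin{equation}\label{res2}
|m_\eps-m_0|\le C\eps^{1/2}
\end{equation}
(Theorem \ref{sys}). A laminate with two unknowns shows that \eqref{res2} is sharp, and that the uniform estimate \eqref{res1} fails for systems even with $C^2$ data on a ball (Theorem \ref{ex}). We do not know whether one may take $\gamma=0$ in \eqref{res1}, or whether \eqref{res1} holds for all Lipschitz data.

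Gluing correctors with cut-off functions leads only to \eqref{res2}. To reach \eqref{res1}, we glue the planar solutions $\xi\cdot x+\eps\chi_\xi(x/\eps)$ by smoothed maxima and minima. The interior errors are then Bregman distances between planar solutions. They are nonnegative, so their size is controlled by their mean, which involves $\oW$ only. In place of $H^2$ regularity we prove a contact theorem: outside a set of measure about $t$, the minimizer is nearly touched from above by translates of $t\oW^*(\cdot/t)$.

Several ideas are borrowed. Doubling of variables with an error term goes back to Kuznetsov \cite{Ku}. Caffarelli and Souganidis \cite{CS} regard an oscillating solution as an approximate solution of the limit equation. The double convolution is that of Lasry and Lions \cite{LL}, measure estimates for contact sets are in the spirit of \cite{Sa}, and conjugate functions serve as barriers in \cite{Ce}. The use of maxima and minima of plane-like minimizers is familiar from \cite{CL}.

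Section 2 contains the notation and the preliminary lemmas. In Section 3 we prove a comparison theorem and deduce the contact theorem. Section 4 introduces the gluing operator and compares its oscillating and homogenized energies. The scalar error estimates follow in Section 5, and Section 6 deals with systems. For background we refer to \cite{BD} on homogenization, \cite{CDG} on unfolding and \cite{Gi} on minimizers.

\medskip
\noindent{\bf Keywords:} periodic homogenization, error estimate, convex integrand, Dirichlet condition, Hopf--Lax formula.

\noindent{\bf Mathematics Subject Classification:} 35B27, 49J45, 35J70.

\section{Preliminaries}

\subsection{Notations}

$\bullet$ The datum $g$ is defined and $K_0$-Lipschitz on $\R^n$. Admissible functions are extended by $g$ outside $\Omega$.

\noindent$\bullet$ We set $\rho=\dist(\cdot,\R^n\setminus\Omega)$, $\Omega_r=\{\rho>r\}$ and $\zeta_r=\min\{1,(\rho/r-1)^+\}$. Then $|\Omega\setminus\Omega_r|\le Cr$ and $\|\nabla\zeta_r\|_{L^1}\le C$.

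\noindent$\bullet$ The constants depend only on $n$, $N$, $\Lambda$, $\Omega$, $K_0$, an upper bound for $p$, and the exponent $\gamma$. We may and do assume that $\eps$ is small. We set $\ell=|\ln\eps|$ and write $A\lesssim B$ for $A\le C\ell^CB$.

\noindent$\bullet$ The medium is shifted by a parameter $y\in Y'=]-1,1[^n$. For functions of $(x,y)$, the operators $\nabla$ and $\dv$ act on $x$, and $W(P)$ stands for $W(x/\eps+y,P)$. Mean values are denoted $\mint$.

\noindent$\bullet$ We call \emph{scalar case} the following situation: $N=1$, $\Omega$ is convex, and for every $x_0\in\partial\Omega$ there are $\xi^\pm$ with $|\xi^\pm|\le K_0$ such that
\begin{equation}\label{bsc}
\xi^-\cdot(x-x_0)\le g(x)-g(x_0)\le\xi^+\cdot(x-x_0)\qquad\forall x\in\partial\Omega .
\end{equation}
This is the bounded slope condition. It holds for all $C^2$ data on a uniformly convex $C^2$ domain (see \cite[Chapter 1]{Gi}).

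\subsection{A reduction, and the planar solutions}\label{red}

Convexity and \eqref{growth} give
\begin{equation}\label{lipW}
|W(y,\xi)-W(y,\eta)|\le C(1+|\xi|+|\eta|)^{p-1}|\xi-\eta| .
\end{equation}
If $p=1$, we replace $W$ by $W^{1+\kappa}$. Since $W^{1+\kappa}\ge W-\kappa$ and Lipschitz competitors are dense, $m_\eps$, $\oW$ and $m_0$ are recovered as $\kappa\to0$. If $p>1$, we mollify $W$ in $\xi$ at scale $\kappa$ and add $\kappa(1+|\xi|^2)^{p/2}$. This changes $W$ and $\oW$ by at most $C\kappa(1+|\xi|^p)$. Our constants do not depend on $\kappa$. \emph{Hence, in proving the error estimates, we assume that $p>1$ and that $W(y,\cdot)$ is $C^1$ and strictly convex.}

The minimizers $u_\eps$, $u_0$ and the minimizer $\chi_\xi$ of \eqref{cell} with zero mean are then unique. The map $\xi\mapsto\chi_\xi$ is weakly continuous, hence measurable, and $\|\chi_\xi\|_{W^{1,p}(Y)}\le C(1+|\xi|)$. The function $\oW$ is strictly convex and satisfies \eqref{growth}. It is $C^1$, because it is touched from above at $\xi$ by $\int_YW(y,\cdot+\nabla\chi_\xi)$. We set $a=\nabla_\xi W$, $\oa=\nabla\oW$ and
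$$v_\xi(x,y)=\xi x+\eps\chi_\xi\Big({x\over\eps}+y\Big),\qquad P_\xi=\nabla v_\xi .$$
Then $\dv a(P_\xi)=0$, and the means in $y$ of $P_\xi$, $W(P_\xi)$, $a(P_\xi)$ are $\xi$, $\oW(\xi)$, $\oa(\xi)$. The \emph{Bregman distance}
$$D(P,Q)=W(P)-W(Q)-a(Q)\cdot(P-Q)$$
is nonnegative and convex in $P$. It satisfies
\begin{equation}\label{three}
\big(a(X)-a(Q)\big)\cdot(X-P)=D(P,X)+D(X,Q)-D(P,Q).
\end{equation}
Let $\oD$ be the Bregman distance of $\oW$. By the cell equation, $\oD(\xi,\eta)$ is the mean of $D(P_\xi,P_\eta)$. Let $T\ge\eps$ and consider a weight $\omega(x,y)=\omega^0(x)e^{O(\eps/T)}\ge0$. Since $D\ge0$, we get
\begin{equation}\label{avg}
\mint_{Y'}\omega\,D(P_\xi,P_\eta)\,dy=e^{O(\eps/T)}\,\omega^0\,\oD(\xi,\eta).
\end{equation}
It is essential below that this error is a relative one.

If $N=1$, a local minimizer in a ball $B_{2r}$ satisfies the estimates of Caccioppoli and De Giorgi (see \cite[Chapters 6 and 7]{Gi})
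\begin{equation}\label{DG}
\mint_{B_r}|\nabla u|^p\le C\Big(1+{1\over r}\osc_{B_{2r}}u\Big)^p,\qquad
\osc_{B_r}u\le Cr\Big(1+\mint_{B_{2r}}|\nabla u|^p\Big)^{1/p}.
\end{equation}
Their proofs use only hole filling and the Sobolev inequality, and the constants stay bounded as $p\to1$. In particular $\|\chi_\xi\|_{L^\infty}\le C(1+|\xi|)$.

\subsection{Two lemmas}

The first lemma restores the boundary condition and removes the shift.

\begin{lemma}\label{bdry}
Let $\eps\le h\le1$ and let $V\in L^p(Y';W^{1,p}(\Omega;\R^N))$ satisfy
$$\mint_{Y'}\int_{\Omega\setminus\Omega_{2\sqrt nh}}\big(h^{-p}|V-g|^p+|\nabla V|^p\big)\le Ch .$$
Then $m_\eps\le\mint_{Y'}\int_\Omega W(\nabla V)+Ch$. If $V$ does not depend on $y$, the admissible function $\widetilde V=g+\zeta_{\sqrt nh}(V-g)$ satisfies $E_0(\widetilde V)\le E_0(V)+Ch$.
\end{lemma}

\begin{proof}
Set $g_y=g(\cdot+\eps y)$ and $V_y=g_y+\zeta_{\sqrt nh}(V(\cdot,y)-g_y)$. The function $V_y(\cdot-\eps y)$ is admissible in \eqref{pb}, and its energy is $\int_{\Omega-\eps y}W(\nabla V_y)$. On $\Omega_{2\sqrt nh}$ we have $V_y=V$. The remaining set contributes at most $Ch$ on average over $y$. The second assertion is obtained in the same way, without shift.
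\end{proof}

\emph{From here to the end of Section 5 we are in the scalar case.}

\begin{lemma}\label{lip}
There is a $K_0$-Lipschitz function $w$ on $\R^n$ such that $|u_\eps-w|\le C\eps$. The function $u_0$ is $K_0$-Lipschitz.
\end{lemma}

\begin{proof}
By \eqref{bsc} we may compare $u_\eps$ with $v_{\xi^\pm}(\cdot,0)$ plus constants. This gives
\begin{equation}\label{barrier}
|u_\eps(x)-g(x_0)|\le K_0|x-x_0|+C\eps\qquad\forall x_0\in\partial\Omega .
\end{equation}
Let $k\in\eps\Z^n$. If $x$ or $x+k$ lies outside $\Omega$, it follows that
\begin{equation}\label{latt}
|u_\eps(x+k)-u_\eps(x)|\le K_0|k|+C\eps .
\end{equation}
The comparison principle in $\Omega\cap(\Omega-k)$ extends \eqref{latt} to a.e. $x$.

Let $\omega$ be the oscillation of $u_\eps$ on an $\eps$-cell, and let $B_{R\eps}$ be a concentric ball, with $R$ large. If $B_{2R\eps}\not\subset\Omega$, then $\omega\le CR\eps$ by \eqref{barrier}. Otherwise, \eqref{latt} gives $\osc_{B_{2R\eps}}u_\eps\le\omega+CR\eps$. By $\eqref{DG}_1$, some cell has a concentric ball of radius $2\sqrt n\eps$, contained in $B_{R\eps}$, on which the mean of $|\nabla u_\eps|^p$ is at most $C(1+\omega/(R\eps))^p$. By $\eqref{DG}_2$ the oscillation on that cell is at most $C(\eps+\omega/R)$. Using \eqref{latt} again, $\omega\le C\omega/R+CR\eps$. Fixing $R$ large, we get $\omega\le C\eps$.

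Therefore $|u_\eps(x)-u_\eps(z)|\le K_0|x-z|+C\eps$, and we take $w(x)=\mathop{\rm ess\,inf}_z\{u_\eps(z)+K_0|x-z|\}$. The same inequality holds for $u_0$ and every $\eps$, since $\oW$ is itself a periodic integrand.
\end{proof}

\subsection{The Hopf--Lax operators}

Let $L=\oW^*$, $K=K_0+3$, $B=\{|\xi|\le K\}$ and $c_0=\max_B|\oa|\le C$. For a $K$-Lipschitz function $\phi$ on $\R^n$ and $t>0$, we set $S_0\phi=\phi$ and
$$S_t\phi(z)=\max_x\Big\{\phi(x)-tL\Big({x-z\over t}\Big)\Big\},\qquad
S_{-t}\phi(x)=\min_z\Big\{\phi(z)+tL\Big({x-z\over t}\Big)\Big\}.$$
We recall their standard properties (see \cite[Section 3.3]{Ev}). They preserve order and Lipschitz bounds, and form a semigroup for each sign of $t$. We have $|S_{\pm t}\phi-\phi|\le Ct$ and $S_tS_{-t}\phi\le\phi\le S_{-t}S_t\phi$. The function $F_r=S_r\phi$, $r\in\R$, satisfies
\begin{equation}\label{HJ}
\partial_rF=\oW(\nabla F)\qquad\hbox{a.e.}
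\end{equation}
Optimal points satisfy $|x-z|\le c_0t$. The operators are unchanged if $L$ is replaced by
$$L_K(q)=\max_{\xi\in B}\{q\cdot\xi-\oW(\xi)\}=\min_{q'}\{L(q')+K|q-q'|\}.$$

We write $\cA\phi=\dv\oa(\nabla\phi)$, in the sense of distributions.

\begin{lemma}\label{max}
(i) Let $\phi_1,\dots,\phi_k$ be locally Lipschitz, with $\cA\phi_i\ge-c_i$ in an open set, the $c_i$ being constants. Then $\phi=\max_i\phi_i$ satisfies $\cA\phi\ge-\max\{c_i\,|\,\phi_i=\phi\}$ there.

\noindent(ii) Let $\phi$ be $K$-Lipschitz and $t>0$. Then $\cA S_t\phi\ge-n/t$ in $\R^n$. If $\cA\phi\ge-c$ in $\Omega_r$, then $\cA S_t\phi\ge-c$ in $\Omega_{r+c_0t}$.
\end{lemma}

\begin{proof}
(i) For two functions, test the inequalities with $\psi h(\phi_1-\phi_2)$ and $\psi(1-h(\phi_1-\phi_2))$, where $\psi\ge0$ and $h$ is a nondecreasing approximation of ${\bf 1}_{]0,\infty[}$. In the sum, the term containing $h'$ is nonnegative because $\oa$ is monotone. Drop it and pass to the limit. This argument allows variable right-hand sides, so we conclude by induction.

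(ii) The inequality $\cA\phi_k\ge-c$ passes to locally uniform limits $\phi$ of locally equi-Lipschitz sequences. Indeed the measures $\cA\phi_k$ are locally bounded, so $\int\psi(\oa(\nabla\phi_k)-\oa(\nabla\phi))\cdot\nabla(\phi_k-\phi)\to0$, and the gradients converge in measure. By (i) it also passes to suprema of such families. Now $S_t\phi$ is a supremum of functions $z\mapsto {\rm const}-tL((x-z)/t)$, whose flux is $(x-z)/t$. It is also the supremum of $\phi(\cdot+tq)-tL(q)$ over $|q|\le c_0$.
\end{proof}

The next lemma replaces the usual Jacobian estimate on contact sets.

\begin{lemma}\label{flow}
Let $F,G$ be solutions of \eqref{HJ} on $[s,2s]\times\R^n$, Lipschitz in $(r,x)$ and $K$-Lipschitz in $x$. Assume that $\cA F_r\ge-f_r$ in $\Omega_{Cs}$, with $f\ge0$ bounded. For $c\in\R$ set $Z_r=\{x\in\Omega\,|\,F_r-G_r>c\}$. Then
$$|Z_r|\le|Z_s|+\int_s^r\int_{Z_{r'}}f_{r'}\,dx\,dr'+Cs\qquad\forall r\in[s,2s].$$
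\end{lemma}

\begin{proof}
Let $h$ be smooth and nondecreasing with $0\le h\le1$, and let $\zeta=\zeta_{Cs}$. By convexity of $\oW$, we have $\partial_rh(F-G)\le\oa(\nabla F)\cdot\nabla h(F-G)$. Hence
$${d\over dr}\int\zeta h(F-G)\le\int\zeta h(F-G)f+c_0\|\nabla\zeta\|_{L^1}.$$
Integrate in $r$, let $h$ increase to ${\bf 1}_{]c,\infty[}$, and use $\int_\Omega(1-\zeta)\le Cs$.
\end{proof}

\subsection{Exponential means of planar solutions}

For $\eps\le T\le1$, $0<t\le1$ and $z\in\R^n$ we set
$$\Gamma_{t,z}(x,y)=T\ln\int_B\exp{v_\xi-\xi\cdot z-t\oW(\xi)\over T}\,d\xi,\qquad
\theta(\xi|t,z)=\exp{v_\xi-\xi\cdot z-t\oW(\xi)-\Gamma_{t,z}\over T}.$$
For each $(x,y)$, the function $\theta(\cdot|t,z)$ is a probability density on $B$, and $\nabla\Gamma_{t,z}$ is the corresponding mean of $P_\xi$. \emph{A superscript $0$ indicates that $v_\xi$, $W$, $a$, $D$ are replaced by $\xi\cdot x$, $\oW$, $\oa$, $\oD$.} The correctors being bounded, we have $|\Gamma-\Gamma^0|\le C\eps$ and $\theta=\theta^0e^{O(\eps/T)}$.

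\begin{lemma}\label{gibbs}
With $q=(x-z)/t$, we have
\begin{gather}
-C\ell T-C\eps|x-z|\le\Gamma_{t,z}-tL_K(q)\le CT,\label{G1}\\
\int_B\oa(\xi)\cdot(\xi-\nabla\Gamma^0_{t,z})\,\theta^0d\xi\le{nT\over t},\qquad
\int_B\big(\oW(\xi)-q\cdot\xi+L_K(q)\big)\,\theta\,d\xi\le{CT\over t}.\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\xi_*$ maximize $q\cdot\xi-\oW(\xi)$ over $B$. The upper bound in \eqref{G1} is clear. For the lower bound, integrate over $(1-\eps)\xi_*+\eps B$ only. For any $\xi_0\in B$ we have $\int_B\dv_\xi((\xi-\xi_0)\theta^0)\,d\xi\ge0$, that is,
$$\int_B(\oa(\xi)-q)\cdot(\xi-\xi_0)\,\theta^0d\xi\le nT/t .$$
The choice $\xi_0=\nabla\Gamma^0_{t,z}$ gives $\eqref{G2}_1$. The choice $\xi_0=\xi_*$, the convexity of $\oW$ and $\theta\le C\theta^0$ give $\eqref{G2}_2$.
\end{proof}

\section{A comparison theorem and a contact theorem}

We fix $\gamma\in]0,1/4[$ and set
$$\delta=\eps^\gamma,\qquad s_0=\ell^2\eps^{1-2\gamma},\qquad\cD=\{2^ks_0\;|\;k=0,1,\dots\}\cap\,]0,1].$$
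In this section $w$ is the function given by Lemma \ref{lip}. The first theorem says that $S_sw$ is close to an approximate subsolution of the homogenized equation.

\begin{theorem}\label{comp}
For every $s\in\cD$ there is a $K$-Lipschitz function $\phi_s$ on $\R^n$ such that
$$|\phi_s-S_sw|\le s_0\quad\hbox{in }\R^n,\qquad\cA\phi_s\ge-\delta/s\quad\hbox{in }\Omega_{(c_0+3)s}.$$
\end{theorem}

\begin{proof}
{\it Step 1. An obstacle problem.} Set $U=S_sw$ and $O=\Omega_{(c_0+2)s}$. Let $\phi$ minimize $\int_O(\oW(\nabla\phi)-\delta\phi/s)$ under the constraints
$$U-\dist(\cdot,\R^n\setminus O)\le\phi\le U\qquad\hbox{in }\R^n .$$
Both obstacles are $(K_0+1)$-Lipschitz, and so is $\phi$. Indeed $\phi(\cdot+e)-(K_0+1)|e|$ solves the same problem with smaller obstacles, and therefore lies below $\phi$. It suffices to prove that $M=\max(U-\phi)\le s_0$, since the lower obstacle is then not touched in $\Omega_{(c_0+3)s}$. We assume that $M>s_0$ and seek a contradiction.

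\medskip\noindent{\it Step 2. Doubling of variables.} Take $T=\eps^{1-2\gamma}$, so that $M>\ell^2T$. Define
$$V=-{T\over2}\ln\int_{\R^n}e^{-2(\phi(z)+\Gamma_{s,z})/T}dz,\qquad\theta(z)=e^{2(V-\phi(z)-\Gamma_{s,z})/T}.$$
By \eqref{G1} and the choice of $K$, we have $\phi(z)+\Gamma_{s,z}\ge\phi(x)+|x-z|-C$. Consequently
\begin{equation}\label{tail}
|V-S_{-s}\phi|\le C\ell T,\qquad\theta(z)\le\eps^{-C}\min\{1,e^{2(C-|x-z|)/T}\}.
\end{equation}
Given $(x,y)$, let $(z,\xi)$ and $(z',\xi')$ be independent, each with density $\theta(z)\theta(\xi|s,z)$, and let $\E$ denote the expectation. Set $u(x,y)=u_\eps(x+\eps y)$, so that $|u-w|\le C\eps$, and
$$\langle F\rangle={1\over{\cal Z}}\mint_{Y'}\int_\Omega\zeta_s\,e^{(u-V)/T}\,\E F\;dx\,dy,$$
where ${\cal Z}$ is such that $\langle1\rangle=1$. All these weights depend on $y$ only through a factor $e^{O(\eps/T)}$, so \eqref{avg} applies.

The definitions of $S_{\pm s}$ give $\max(w-S_{-s}\phi)=M$. If $x\notin\Omega_{2s}$, an optimal point for $S_{-s}\phi(x)$ lies outside $O$, where $\phi=U$; hence $w(x)\le S_{-s}\phi(x)$. Integrating over a ball of radius $\eps$ around a maximum point, we obtain ${\cal Z}\ge\eps^{C-\ell}$. Two sets are therefore negligible.

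First, $e^{(u-V)/T}\le\eps^{-C}$ on $\Omega\setminus\Omega_{2s}$. So the terms containing $\nabla\zeta_s$ below are $O(\eps^3)$.

Second, on the set $U(z)-\phi(z)\le T$, estimate \eqref{G1} gives
$$e^{(u-V)/T}\theta(z)=e^{(u-\phi(z)-\Gamma_{s,z})/T}\theta(z)^{1/2}\le\eps^{-C}e^{C\eps|x-z|/T}\theta(z)^{1/2}.$$
With \eqref{tail} this yields $\langle{\bf 1}_{\{U(z)-\phi(z)\le T\}}\rangle\le\eps^3$.

\medskip\noindent{\it Step 3. Integration by parts in $z$.} Set $\eta=\nabla\phi(z)$, $\eta'=\nabla\phi(z')$ and $q=(x-z)/s$. We have
$$\nabla_z\theta(z)={2\over T}\,\theta(z)\int_B(\xi-\eta)\theta(\xi|s,z)\,d\xi .$$
Integrating against constant vectors and against $q$, we get
\begin{equation}\label{z1}
\E(\xi-\eta)=0,\qquad\E\,q\cdot(\xi-\eta)={nT\over2s}.
\end{equation}
Let $\varphi=\min\{1,(U-\phi)/T\}\,\theta$. Adding a small positive multiple of $\varphi$ to $\phi$ respects the constraints, so $\int\oa(\nabla\phi)\cdot\nabla_z\varphi\,dz\ge(\delta/s)\int\varphi\,dz$. Moreover $\varphi=\theta$ outside the second negligible set, and $|\nabla_z\varphi|\le C\theta/T$. Hence
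\begin{equation}\label{z2}
\Theta:=\langle\oa(\eta)\cdot(\xi-\eta)\rangle\ge{\delta T\over4s}.
\end{equation}
Finally, $\oW(\eta)\ge q\cdot\eta-L_K(q)$. So $\eqref{G2}_2$ and \eqref{z1} give
\begin{equation}\label{z3}
\langle\oD(\xi,\eta)\rangle+\Theta=\langle\oW(\xi)-\oW(\eta)\rangle\le CT/s .
\end{equation}

\noindent{\it Step 4. Integration by parts in $x$.} Write
$$X=\nabla u,\quad P=P_\xi,\quad P'=P_{\xi'},\quad Q=P_\eta,\quad Q'=P_{\eta'},\qquad\sigma=a(X)-a(Q').$$
For fixed $y$ and $z'$, the field $\sigma$ is divergence free in $\Omega_s$. The logarithmic gradient of the weight $e^{(u-V)/T}\theta(z)\theta(\xi|s,z)\theta(z')$ is $H/T$, where
$$H=X+P+3\nabla V-3\nabla\Gamma_{s,z}-2\nabla\Gamma_{s,z'}.$$
For $\psi=1$ and for $\psi=\eps(\chi_\xi-\chi_\eta)(x/\eps+y)$ we thus have
\begin{equation}\label{ibp}
T\langle\sigma\cdot\nabla\psi\rangle+\langle\psi\,\sigma\cdot H\rangle=O(\eps^3).
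\end{equation}

Take first $\psi=1$. By independence, $\langle\sigma\cdot H\rangle=\langle2\sigma\cdot(X-P')-\sigma\cdot(X-P)\rangle$. Then \eqref{three} gives
\begin{equation}\label{x1}
\langle D(P,X)+D(X,Q')+D(P,Q')\rangle=2\langle D(P,Q)\rangle+O(\eps^3).
\end{equation}
By \eqref{avg} and \eqref{z3}, both sides are at most $CT/s$. Now $H$ is a linear combination of vectors $X-\widetilde P$, where $\widetilde P$ is a conditional mean of $P$ or of $P'$. Hence \eqref{three} and the convexity of $D$ in its first argument give $\langle|\sigma\cdot H|\rangle\le CT/s$.

Take next the second function $\psi$. Then $|\psi|\le C\eps$ and $\nabla\psi=P-Q-(\xi-\eta)$. By \eqref{z1} and independence, $\langle\sigma\cdot(\xi-\eta)\rangle=0$. So \eqref{ibp} and \eqref{three} give
$$\langle D(Q,X)-D(Q,Q')-D(P,X)+D(P,Q')\rangle=\langle\sigma\cdot(P-Q)\rangle\le C\eps/s .$$
We add \eqref{x1} and drop the nonnegative term $\langle D(Q,X)+D(X,Q')+D(Q,Q')\rangle$. We are left with
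\begin{equation}\label{x2}
\langle D(P,Q')-D(P,Q)-D(Q,Q')\rangle\le C\eps/s .
\end{equation}

\noindent{\it Step 5. Conclusion.} By \eqref{three} for $\oW$ and by \eqref{z1},
$$\langle\oD(\xi,\eta')-\oD(\xi,\eta)-\oD(\eta,\eta')\rangle=\langle(\oa(\eta)-\oa(\eta'))\cdot(\xi-\eta)\rangle=\Theta>0 .$$
By \eqref{x1} and \eqref{avg} we have $\langle\oD(\xi,\eta')\rangle\le CT/s$. Hence all three terms on the left are at most $CT/s$. By \eqref{avg}, each differs from its counterpart in \eqref{x2} by at most $C\eps/s$. Thus $\Theta\le C\eps/s$. This contradicts \eqref{z2}, because $\delta T=\eps^{1-\gamma}$.
\end{proof}

The error $\delta/s$ in Theorem \ref{comp} is spread over the whole domain. We now confine it to smaller and smaller sets, using that $u_\eps$ is both a subsolution and a supersolution.

\begin{theorem}\label{contact}
There is $\lambda$ with $s_0\le\lambda\lesssim s_0$ such that
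\begin{equation}\label{cont}
\big|\{x\in\Omega\;|\;S_{-t}S_tw>w+\lambda\}\big|\lesssim t\qquad\forall t\in\cD .
\end{equation}
The same estimate holds with $u_0$ in place of $w$.
\end{theorem}

\begin{proof}
All sets below are subsets of $\Omega$. We set
$$b^+(t,\lambda)=|\{S_{-t}S_tw-w>\lambda\}|,\qquad b^-(t,\lambda)=|\{w-S_tS_{-t}w>\lambda\}| .$$
Let $\lambda\ge s_0$, $M\ge1$ and $\kappa>0$. We claim that
\begin{equation}\label{iter}
\forall t\in\cD,\ \ b^\pm(t,\lambda)\le M(t+\kappa)\quad\Longrightarrow\quad
\forall t\in\cD,\ \ b^\pm(t,C\ell^3\lambda)\le C\ell M(t+\delta\kappa).
\end{equation}
The premise is trivial for $\lambda=s_0$, $\kappa=1$ and $M=1+|\Omega|$. After $\lceil1/\gamma\rceil$ iterations we have $\kappa\le\eps$, which gives \eqref{cont}. The statement on $u_0$ is the particular case $W=\oW$.

Replacing $W(y,\xi)$, $g$, $w$ by $W(y,-\xi)$, $-g$, $-w$ exchanges $b^+$ and $b^-$. So it is enough to prove the conclusion of \eqref{iter} for $b^+$. We write
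$$U_r=S_rw,\qquad R_{t,r}=S_{r+t}S_{-t}w\le U_r .$$

\noindent{\it Step 1.} We show that, with $\lambda_1=C\ell\lambda$,
\begin{equation}\label{st1}
|\{U_r-R_{t,r}>\lambda_1\}|\le CM(t+\kappa)\qquad\hbox{for }t\in\cD,\quad s_0\le r\le t .
\end{equation}
Let $\mu(r,c)=|\{U_r-R_{t,r}>c\}|$. Then $\mu(s_0,\lambda+Cs_0)\le b^-(t,\lambda)$. For $s\in\cD$ and $r\in[s,2s]$, Theorem \ref{comp} and Lemma \ref{max} give
$$|S_{r-s}\phi_s-U_r|\le s_0,\qquad\cA S_{r-s}\phi_s\ge-\delta/s\quad\hbox{in }\Omega_{Cs}.$$
Lemma \ref{flow} and Gronwall's inequality yield $\mu(r,c+2s_0)\le e^\delta(\mu(s,c)+Cs)$. There are at most $C\ell$ dyadic steps and $\delta\ell\le1$, so \eqref{st1} follows.

\medskip\noindent{\it Step 2.} We build a better subsolution. Fix $s\in\cD$ and let $\cD_s=\{t\in\cD\,|\,t\ge s/\delta\}$. For $r\in[s,2s]$ set
$$F_r=\max\Big\{S_{r-s}\phi_s,\ \max_{t\in\cD_s}\big(R_{t,r}+3\lambda_1\log_2(t/s_0)\big)\Big\}.$$
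This function satisfies \eqref{HJ}, and $|F_r-U_r|\le\lambda_2:=C\ell\lambda_1$.

If the entry of index $t\le1/2$ attains the maximum at some point, comparison with the entry $2t$ gives $U_r-R_{2t,r}\ge3\lambda_1$ there. By \eqref{st1}, this happens on a set of measure at most $CM(t+\kappa)$. The same bound is trivial for $t>1/2$.

If the first entry attains the maximum, then $U_r-R_{t,r}\ge2\lambda_1$ for $t=\min\cD_s\le2s/\delta$. This happens on a set of measure at most $CM(s/\delta+\kappa)$. Again the bound is trivial if $\cD_s$ is empty.

Since $\cA R_{t,r}\ge-n/t$, Lemma \ref{max} gives $\cA F_r\ge-f_r$ in $\Omega_{Cs}$, with
\begin{equation}\label{st2}
\int_\Omega f_r\le CM\Big({\delta\over s}\Big({s\over\delta}+\kappa\Big)+\sum_{t\in\cD_s}{t+\kappa\over t}\Big)\le CM\Big(\ell+{\delta\kappa\over s}\Big).
\end{equation}

\noindent{\it Step 3.} Fix $t\in\cD$. For $r\le t$ set $G_r=S_{r-t}S_tw$ and $\nu(r,c)=|\{G_r-U_r>c\}|$, so that $\nu(t,0)=0$. Let $s\in\cD$, $s<t$. We apply Lemma \ref{flow} to the sets $\{F_r-G_r>-c-2\lambda_2\}$ and pass to complements. By \eqref{st2},
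$$\nu(s,c+3\lambda_2)\le\nu(2s,c)+CM(\ell s+\delta\kappa).$$
Summing over $s$ gives $\nu(s_0,C\ell\lambda_2)\le C\ell M(t+\delta\kappa)$. Since $G_r$ and $U_r$ vary by at most $Cs_0$ for $0\le r\le s_0$, this proves \eqref{iter}.
\end{proof}

\section{A gluing operator}

In this section $w$ is any $K_0$-Lipschitz function satisfying \eqref{cont}. Let $\Omega'$ be a fixed ball containing the $(c_0+1)$-neighborhood of $\Omega$. For $\lambda\le T\le1$ and $(x,y)\in\Omega\times Y'$ we define
$$V_T=-T\ln\sum_{t\in\cD}t^{\ell^2}\int_{\Omega'}e^{-(S_tw(z)+\Gamma_{t,z})/T}dz .$$
The factor $t^{\ell^2}$ favors the largest $t$ at which there is contact. Let $\E_T$ be the expectation in $(t,z,\xi)\in\cD\times\Omega'\times B$ for the probability density
$$\theta_T=t^{\ell^2}e^{(V_T-S_tw(z)-\Gamma_{t,z})/T}\,\theta(\xi|t,z).$$
We have
\begin{equation}\label{Vprop}
\nabla V_T=\E_TP_\xi,\qquad|V_T-V_T^0|\le C\eps,\qquad\theta_T=\theta^0_Te^{O(\eps/T)}.
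\end{equation}
With $\zeta=\zeta_{\sqrt n\eps}$, we set
$$\cI(F)=\mint_{Y'}\int_\Omega\zeta F\,dx\,dy,\qquad J_T=\cI\big(\E_TW(P_\xi)\big),\qquad J^0_T=\cI\big(\E^0_T\oW(\xi)\big).$$

\begin{theorem}\label{glue}
We have
\begin{equation}\label{gl1}
|V_\lambda-w|\lesssim\lambda,\qquad|J_\lambda-J^0_\lambda|\lesssim\eps .
\end{equation}
Moreover, every $u\in L^p(Y';W^{1,p}(\Omega))$ with $|u-w|\le C\eps$ satisfies
\begin{equation}\label{gl2}
\big|\cI(W(\nabla u))-J_\lambda-\cI\big(\E_\lambda D(\nabla u,P_\xi)\big)\big|\lesssim\lambda ,
\end{equation}
and the same holds for the quantities with superscript $0$.
\end{theorem}

\begin{proof}
{\it Step 1. The law of $t$.} Let $I_t$ be the integral over $\Omega'$ in the definition of $V_T$. By \eqref{G1},
$$-T\ln I_t=S_{-t}S_tw+O(\ell T).$$
Since $w\le S_{-t}S_tw\le w+Ct$ and $s_0\le T$, we get $|V_T-w|\le C\ell^3T$. This proves $\eqref{gl1}_1$. At a point where $S_{-2t}S_{2t}w\le w+\lambda$, the probability of the value $t\le1/2$ is at most
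$$2^{-\ell^2}I_t/I_{2t}\le2^{-\ell^2}\eps^{-C}\le\eps .$$
Hence \eqref{cont} and \eqref{Vprop} give
\begin{equation}\label{law}
\cI\big(\E^0_T(1/t)\big)\lesssim1 .
\end{equation}

\noindent{\it Step 2. The divergence of the flux.} Set $\Sigma_T=\E_Ta(P_\xi)$ and
$$\alpha_T=\E_T\,a(P_\xi)\cdot(P_\xi-\nabla\Gamma_{t,z}),\qquad\beta_T=\E_T\,a(P_\xi)\cdot(P_\xi-\nabla V_T).$$
Each of the last two is the mean of $D(P_{\xi'},P_\xi)$ over two copies of $\xi$. The copies are independent given $(t,z)$ for $\alpha_T$, and independent for $\beta_T$. So both quantities are nonnegative, and \eqref{avg} applies to them. Since $T\nabla\ln\theta_T=P_\xi-2\nabla\Gamma_{t,z}+\nabla V_T$ and $\dv a(P_\xi)=0$, we have
\begin{equation}\label{div}
T\dv\Sigma_T=2\alpha_T-\beta_T .
\end{equation}
By $\eqref{G2}_1$ and \eqref{law}, $\cI(\alpha^0_T)\lesssim T$. Integrating the homogenized version of \eqref{div} against $\zeta$, we get $\cI(\beta^0_T)\le2\cI(\alpha_T^0)+CT$. Therefore
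\begin{equation}\label{ab}
\cI(\alpha_T+\beta_T+\alpha^0_T+\beta^0_T)\lesssim T .
\end{equation}
Now define
$$\cL_T(f)=\cI(\Sigma_T\cdot\nabla f)={1\over T}\,\cI\big((\beta_T-2\alpha_T)f\big)-\mint_{Y'}\int_\Omega f\,\Sigma_T\cdot\nabla\zeta .$$
By \eqref{Vprop}, $\mint_{Y'}|\Sigma_T|\le C$ and $|\mint_{Y'}\Sigma_T-\Sigma_T^0|\le C\eps/T$. Let $f^0$ be independent of $y$, with $|f-f^0|\le C\eps$. From \eqref{ab} and \eqref{avg} we obtain
\begin{equation}\label{LL}
|\cL_T(f)|\lesssim\|f\|_{L^\infty},\qquad|\cL_T(f)-\cL^0_T(f^0)|\lesssim\eps+{\eps\over T}\|f^0\|_{L^\infty}.
\end{equation}
The first bound holds for $\cL^0_T$ as well. The definition of $D$ gives, for every vector $X$,
\begin{equation}\label{ident}
W(X)=\E_TW(P_\xi)+\Sigma_T\cdot(X-\nabla V_T)+\E_TD(X,P_\xi)-\beta_T .
\end{equation}
We take $X=\nabla u$ and $T=\lambda$, and integrate. Then \eqref{ab} and $\eqref{LL}_1$ give \eqref{gl2}. Its homogenized version follows in the same way.

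\medskip\noindent{\it Step 3. From $T$ to $2T$.} Let $\beta_{T',T}$ be the mean of $D(P_{\xi'},P_\xi)$ when $\xi'$ and $\xi$ are independent, with laws given by $\theta_{T'}$ and $\theta_T$. Taking $X=P_{\xi'}$ in \eqref{ident} and averaging, we get
\begin{equation}\label{two}
J_{T'}-J_T=\cL_T(V_{T'}-V_T)+\cI(\beta_{T',T})-\cI(\beta_T).
\end{equation}
Let $\lambda\le T\le1/2$. By Step 1, $|V^0_{2T}-V^0_T|\lesssim T$. We add the homogenized versions of \eqref{two} for the pairs $(2T,T)$ and $(T,2T)$. The left-hand sides cancel, and we find
$$\cI(\beta^0_{2T,T})+\cI(\beta^0_{T,2T})\lesssim T .$$
Now take $T'=2T$ in \eqref{two} and subtract its homogenized version. By $\eqref{LL}_2$ the first terms on the right differ by $\lesssim\eps$. The other terms are $\lesssim T$, and by \eqref{avg} their relative error is $O(\eps/T)$. Hence
$$\big|(J_{2T}-J^0_{2T})-(J_T-J^0_T)\big|\lesssim\eps .$$
For $T\ge1/2$, \eqref{Vprop} gives directly $|J_T-J^0_T|\le C\eps$. Summing over the at most $C\ell$ values $T=2^k\lambda$ proves $\eqref{gl1}_2$.
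\end{proof}

\section{Error estimates in the scalar case}

\begin{theorem}\label{main}
Let $N=1$, and let $W$ be any periodic convex integrand satisfying \eqref{growth}, with $p\ge1$. Let $\Omega$ be convex and let $g$ satisfy \eqref{bsc}. For every $\gamma>0$ and $0<\eps\le1$,
$$|m_\eps-m_0|\le C\eps^{1-\gamma}.$$
If $p>1$, there are also a minimizer $u_\eps$ of \eqref{pb} and an admissible function $\widetilde u$ such that
$$\|u_\eps-\widetilde u\|_{L^\infty(\Omega)}\le C\eps^{1-\gamma},\qquad E_0(\widetilde u)\le m_0+C\eps^{1-\gamma}.$$
The constant depends only on $n$, $p$, $\Lambda$, $\Omega$, $K_0$ and $\gamma$.
\end{theorem}

\begin{proof}
Since $\lambda\lesssim\eps^{1-2\gamma}$ and $\gamma$ is arbitrary, it suffices to bound the errors by $Ch$, where $h=\ell^C\lambda$ with $C$ large.

\medskip\noindent{\it Step 1. The upper bound.} We apply Theorem \ref{glue} with $w=u_0$. By \eqref{Vprop}, $\mint_{Y'}|\nabla V_\lambda|^pdy\le C$ for a.e. $x$. By \eqref{gl1}, $|V_\lambda-g|\le C(h+\rho)$. So Lemma \ref{bdry} applies. Using then Jensen's inequality, $\eqref{gl1}_2$, and the homogenized version of \eqref{gl2} with $u=u_0$, we get
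$$m_\eps\le\cI(W(\nabla V_\lambda))+Ch\le J_\lambda+Ch\le J^0_\lambda+Ch\le m_0+Ch .$$

\noindent{\it Step 2. The lower bound.} We apply Theorem \ref{glue} with the function $w$ of Lemma \ref{lip} and $u(x,y)=u_\eps(x+\eps y)$. Let $\widetilde u$ be the admissible function obtained from $V^0_\lambda$ by Lemma \ref{bdry}. Then $|\widetilde u-u_\eps|\le Ch$ and $|\nabla\widetilde u|\le C$. Since $W\ge0$ and $D\ge0$,
\begin{equation}\label{chain}
m_\eps\ge\cI(W(\nabla u))\ge J^0_\lambda+\cI\big(\E_\lambda D(\nabla u,P_\xi)\big)-Ch\ge J_\lambda^0-Ch\ge E_0(\widetilde u)-Ch\ge m_0-Ch .
\end{equation}
With Step 1, this proves both assertions for the regularized integrands of Subsection \ref{red}. They pass to the limit; for the second one we use weak compactness and lower semicontinuity.
\end{proof}

Let $\widehat\Omega_\eps$ be the union of the $\eps$-cells contained in $\Omega$. The unfolding operator of \cite{CDG} is given on $\widehat\Omega_\eps\times Y$ by ${\cal T}_\eps(f)(x,y)=f(\eps[x/\eps]+\eps y)$.

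\begin{cor}\label{corr}
In addition to the hypotheses of Theorem \ref{main}, assume that $p\ge2$ and that, for some $c>0$,
$$W\Big(y,{\xi+\eta\over2}\Big)+c|\xi-\eta|^p\le{W(y,\xi)+W(y,\eta)\over2}.$$
Then for every $\gamma>0$, with a constant which also depends on $c$,
$$\|u_\eps-u_0\|_{L^p(\Omega)}+\big\|{\cal T}_\eps(\nabla u_\eps)-\nabla u_0-\nabla_y\chi_{\nabla u_0}\big\|_{L^p(\widehat\Omega_\eps\times Y)}\le C\eps^{1/p-\gamma}.$$
\end{cor}

\begin{proof}
The regularization preserves the assumption, and under it minimizers and correctors converge strongly. So we may keep the setting of Step 2 above. We have $D(P,Q)\ge2c|P-Q|^p$, and the same holds for $\oD$ by averaging. Hence $\|\nabla(\widetilde u-u_0)\|^p_{L^p}\le Ch$, which bounds the first term.

By Step 1, every inequality in \eqref{chain} is an equality up to $Ch$. The Euler equation of $u_0$, tested with $\widetilde u-u_0$, gives
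$$\cI\big(\E^0_\lambda\oD(\xi,\nabla u_0)\big)=J^0_\lambda-m_0+O(h)\le Ch .$$
With \eqref{avg} we obtain $\cI\big(\E_\lambda D(\nabla u,P_\xi)+\E_\lambda D(P_\xi,P_{\nabla u_0(x)})\big)\le Ch$. Therefore
$$\cI\big(|\nabla u-P_{\nabla u_0(x)}|^p\big)\le Ch .$$
We also have $m_\eps-\cI(W(\nabla u))\le Ch$. By \eqref{growth}, the weight $\zeta$ can thus be replaced by $1$ on the set where $x$ and $x+\eps y$ both belong to $\Omega$. For $x\in\widehat\Omega_\eps$ we keep only those $y$ for which $y'=y+x/\eps-[x/\eps]$ lies in $Y$. In the variables $(x,y')$ this is the bound on the second term.
\end{proof}

\begin{remark}\rm
The exponents $1$ and $1/p$ cannot be increased. Take $\Omega=Y$, $1/\eps\in\mathbb N$, $g=x_1$ and $W=b(y_1)|\xi|^p$, with $p\ge2$ and $b$ smooth, positive and nonconstant. The corrector $\chi_{e_1}$ is a nonconstant function of $y_1$, and its flux is constant. With $v=v_{e_1}(\cdot,0)$ we get
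$$m_\eps-m_0=\int_\Omega D(\nabla u_\eps,\nabla v)\ge c\int_\Omega|\nabla(u_\eps-v)|^p\ge c\,\eps .$$
The last inequality follows from the trace inequality in the $\eps^{1-n}$ cells along the face $x_2=0$, where $u_\eps-v=-\eps\chi_{e_1}(x_1/\eps)$.
\end{remark}

\section{The case of systems}

In this section $N$ is arbitrary, $\Omega$ is any bounded Lipschitz domain and $g$ is any $K_0$-Lipschitz function.

\begin{theorem}\label{sys}
For every periodic convex integrand satisfying \eqref{growth} and $0<\eps\le1$,
$$|m_\eps-m_0|\le C\eps^{1/2}.$$
\end{theorem}

\begin{proof}
Choose $h\in\eps\mathbb N$ with $\sqrt\eps\le h\le2\sqrt\eps$, and set $H_h(x)=h^{-n}\prod_i(1-|x_i|/h)^+$. Then $\eps^n\sum_{k\in\Z^n}H_h(\cdot-\eps k)=1$. Using a smooth outward vector field transversal to $\partial\Omega$, we get a diffeomorphism $\Phi$ of $\R^n$ such that
$$\|\Phi-{\rm id}\|_{C^1}\le Ch,\qquad\dist(\Phi(x),\Omega)\ge\sqrt nh\quad\hbox{for }x\notin\Omega_{3\sqrt nh}.$$
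By \eqref{lipW}, for every $v\in W^{1,p}_{loc}$,
\begin{equation}\label{diffeo}
E_0(v\circ\Phi)\le\int_{\Phi(\Omega)}\big(\oW(\nabla v)+Ch(1+|\nabla v|^p)\big).
\end{equation}

\noindent{\it Step 1. The upper bound.} Let $u_1=u_0\circ\Phi$. Then $E_0(u_1)\le m_0+Ch$, and $u_1=g\circ\Phi$ outside $\Omega_{3\sqrt nh}$. Hence
$$V(x,y)=\int H_h(x-z)\Big(u_1(z)+\eps\chi_{\nabla u_1(z)}\Big({x\over\eps}+y\Big)\Big)dz$$
satisfies the hypothesis of Lemma \ref{bdry}. Its gradient differs from $\int H_h(x-z)P_{\nabla u_1(z)}dz$ by at most $C\eps/h$ in $L^p(\Omega\times Y')$. Jensen's inequality and \eqref{lipW} give $m_\eps\le m_0+Ch+C\eps/h$.

\medskip\noindent{\it Step 2. The lower bound.} We remove the periodicity defect of $u_\eps$ (compare \cite{G1}) by averaging over cells. Set $v=H_h*u_\eps$, $\overline u=\int_Yu_\eps(\cdot+\eps y)dy$, $x_k=\eps(k+y)$ and
$$\psi(x,y)=\eps^{n-1}\sum_{k\in\Z^n}H_h(x-x_k)\,(u_\eps-\overline u)(x_k).$$
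This function is periodic in $y$, and $\nabla\overline u(x_k)$ is the mean of $\nabla u_\eps$ on $x_k+\eps Y$. Using $|\nabla H_h|\le Ch^{-n-1}$ and Poincar\'e's inequality, we find
$$\nabla v(x)+\nabla_y\psi=\eps^n\sum_kH_h(x-x_k)\nabla u_\eps(x_k)+e,\qquad
\int_Y|e|^pdy\le C\Big({\eps\over h}\Big)^p\mint_{B(x,Ch)}|\nabla u_\eps|^p .$$
We use $\psi(x,\cdot)$ as a competitor in \eqref{cell}. Jensen's inequality and \eqref{lipW} give
$$\oW(\nabla v(x))\le\big(H_h*W(\cdot/\eps,\nabla u_\eps)\big)(x)+C{\eps\over h}\mint_{B(x,Ch)}(1+|\nabla u_\eps|^p).$$
By \eqref{diffeo}, $E_0(v\circ\Phi)\le m_\eps+Ch+C\eps/h$. Since $v\circ\Phi=(H_h*g)\circ\Phi$ outside $\Omega_{3\sqrt nh}$, Lemma \ref{bdry} ends the proof.
\end{proof}

We now show that this estimate is sharp. Let $(\alpha,\beta)$ be the $1$-periodic function of $y_1$ equal to $(0,1)$, $(1,0)$, $(0,-1)$, $(-1,0)$ on the successive quarters of $]0,1[$. For $u=(u^1,u^2)$ and $0<\kappa\le1$ we set
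\begin{gather*}
r_1(u)=\partial_1u^1-\beta\,\partial_2u^2,\qquad r_2(u)=\kappa\,\partial_1u^2-\alpha\,\partial_2u^1,\\
W_\kappa(y,\nabla u)=|r_1(u)|+|r_2(u)|+\big((|\nabla u|-2)^+\big)^p .
\end{gather*}
These integrands are convex and satisfy \eqref{growth} uniformly in $\kappa$.

\begin{theorem}\label{ex}
Let $\Omega$ be any bounded convex domain, $\eps^{1/3}\le\kappa\le1$ and $h=\sqrt{\eps/\kappa}$. For $W=W_\kappa$, $g=(\kappa h\sin(x_2/h),0)$ and $\eps$ small, we have
$$m_0=0,\qquad m_\eps\ge c\sqrt{\kappa\eps},$$
where $c>0$ depends only on $\Omega$.
\end{theorem}

\begin{proof}
For $\xi=\nabla g(x)$, take $\chi=(0,\chi^2(y_1))$ with $\partial_1\chi^2=\alpha\cos(x_2/h)$ in \eqref{cell}. This gives $\oW(\xi)=0$, hence $m_0=0$.

From now on $\alpha$ and $\beta$ are evaluated at $x_1/\eps$. Let $(A_1,A_2)$ be the function of $x_1$ defined by
$$A_1'=-\eps^{-1/2}\alpha A_2,\qquad A_2'=\eps^{-1/2}\beta A_1,\qquad(A_1,A_2)(0)=(1,0).$$
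With $\tau=\sqrt\eps/4$, the transfer matrix over one period is
$$\begin{pmatrix}1-\tau^2+\tau^4&\tau^3\\ \tau^3&1+\tau^2\end{pmatrix}.$$
So $A_1=e^{-x_1/16}+O(\sqrt\eps)$ and $A_2=O(\sqrt\eps)$ on bounded sets. The functions
$$\varphi_1=A_1\sin(x_2/h),\qquad\varphi_2=\kappa^{-1/2}A_2\cos(x_2/h)$$
are therefore uniformly bounded on $\Omega$. They satisfy $\partial_1\varphi_1=\alpha\partial_2\varphi_2$ and $\kappa\partial_1\varphi_2=\beta\partial_2\varphi_1$. Hence $\int_\Omega(r_1(u)\varphi_1+r_2(u)\varphi_2)$ takes the same value for all admissible $u$, and its modulus is at most $Cm_\eps$. For $u=g$ this value is
$$-\sqrt\kappa\int_\Omega\alpha A_2\cos^2(x_2/h)\,dx=\sqrt{\kappa\eps}\int_\Omega A_1'(x_1)\cos^2(x_2/h)\,dx .$$
Integrating first in $x_1$, we see that the last integral tends to $-{1\over32}\int_\Omega e^{-x_1/16}dx\ne0$ as $\eps\to0$, uniformly in $\kappa$.
\end{proof}

For $\kappa=1$ the integrand is fixed, the data are $1$-Lipschitz and the error is at least $c\,\eps^{1/2}$. So Theorem \ref{sys} is sharp for all $n\ge2$ and $p\ge1$. For $\kappa=\eps^{1/3}$ the data are bounded in $C^2$, so on a ball their components satisfy \eqref{bsc} uniformly, and the error is at least $c\,\eps^{2/3}$. Thus Theorem \ref{main} does not extend to systems. For systems with $C^2$ data, the best uniform exponent lies between $1/2$ and $2/3$, and we have not determined it.

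\end{document}
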